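\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\lk}{\operatorname{lk}}

\begin{document}

\title[Symplectic manifolds fiber over every manifold]{Every closed manifold is the base of a fiber bundle with symplectic total space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed manifold is the base of a smooth fiber bundle with simply connected fiber whose total space is a closed symplectic manifold. We introduce a surgery along Donaldson divisors which removes double points of Lagrangian immersions. Combined with generalized Dehn twists it produces symplectic mapping tori with prescribed homology, and out of these we assemble closed symplectic manifolds with prescribed homotopy type.
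\end{abstract}
\maketitle

\section{Introduction and Statement of Main Results}

A closed symplectic manifold is subject to two evident topological restrictions, which we record in their stable form.

\begin{definition}
A closed connected manifold $M^{2n}$ is admissible if it has a stable complex structure and a class $a\in H^2(M;\Z)$ with $a^n>0$.
\end{definition}

In dimension four there are further restrictions \cite{Ta}. In higher dimensions none is known for almost complex manifolds, and Eliashberg has raised the possibility that none exists \cite{El15}. An odd dimensional counterpart of this question is how broad the class of 2-calibrated foliations is. These are the codimension one foliations which carry a closed 2-form non-degenerate on the leaves. Mart\'inez Torres studied them by means of Donaldson submanifolds and generalized Dehn surgery \cite{MT}, and Venugopalan showed that Novikov's theorem fails for them \cite{Ve}. Here we apply the same tools to the simplest 2-calibrated foliations, the symplectic mapping tori, and draw conclusions about closed symplectic manifolds.

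One way to measure a class of manifolds is to ask what its members can be mapped onto. Gompf proved that closed symplectic manifolds have arbitrary finitely presented fundamental group \cite{Go95}. Fine and Panov proved that every closed oriented manifold of even dimension receives a map of positive degree from a closed symplectic manifold \cite{FP}. It is much more demanding to ask for a submersion. The total space must then reproduce all the topology of the base, and any additional topology must be spread evenly over it. The classical constructions need a base which is already symplectic \cite{Th}, or which carries a fat connection \cite{We}, as in the case of twistor spaces of manifolds with pinched curvature \cite{Re}.

\subsection{Statement of results}

Our main result is that no hypothesis on the base is needed.

\begin{theorem}\label{thm:main}
Let $B$ be a closed connected smooth manifold. Then there exist a closed symplectic manifold $X$ and a smooth fiber bundle $X\rightarrow B$ with simply connected fiber.
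\end{theorem}

The manifold $B$ may be odd dimensional or non-orientable. The fibers are not claimed to be symplectic. The statement is false for K\"ahler manifolds, already for $B=S^1$. Pulling back along the bundle gives the following.

\begin{corollary}
Every foliation of a closed manifold has the same leaf space and holonomy pseudogroup as a foliation of a closed symplectic manifold with the same fundamental group. The fundamental group of any closed aspherical manifold is that of a closed symplectic manifold whose universal cover is the product of a contractible manifold and a closed one.
\end{corollary}

The symplectic input for theorem \ref{thm:main} is a realization result for homotopy types.

\begin{theorem}\label{thm:product}
There is a closed simply connected symplectic 10-manifold $Z$, with $\chi(Z)=0$, such that for every admissible $M$ of dimension $4m\geq 8$ the product $M\times Z$ is homotopy equivalent to a closed symplectic manifold.
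\end{theorem}

We do not prove that $M$ itself is symplectic; see subsection \ref{ssec:further}.

The paper is organized as follows. Section \ref{sec:def} collects definitions and known results. In section \ref{sec:knot} we replace the normal disks of a divisor by Milnor fibers of a plane cusp. This is a form of the knot surgery of Fintushel and Stern \cite{FS} which allows a non-trivial normal bundle. In section \ref{sec:whitney} we show that it removes Lagrangian double points. The sections used there are modeled on those of \cite{AGM,AMP}.

In section \ref{sec:models} we construct a symplectic manifold which differs from an admissible $M$ only in the middle dimension. We argue by induction over divisors, in the spirit of \cite{El15,EMu}. The topological preparation follows \cite{BCS}, and the use of a common overtwisted manifold to compare two contact structures comes from \cite{CoE,La}.

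In section \ref{sec:acyclic} we find a symplectomorphism whose mapping torus cancels the superfluous homology, as happens for open books \cite{Wi}. In section \ref{sec:proofs} we kill the resulting fundamental group, by a gluing patterned on fiber products of elliptic surfaces \cite{Sc}, and prove theorems \ref{thm:main} and \ref{thm:product}.

\section{Definitions and basic results}\label{sec:def}

\subsection{Divisors and walls}
A \emph{divisor} is a closed symplectic submanifold of codimension two. Let $\Pi$ be the Poisson bivector, normalized so that $\Pi(dx,dy)=1$ for the form $dx\wedge dy$. A section $s$ of a complex line bundle is \emph{positive} if $\Pi(\mathrm{Re}\nabla s,\mathrm{Im}\nabla s)>0$ along its zero set. The zero set is then symplectic, and $\nabla s$ identifies its oriented normal bundle with the line bundle.

For a symplectomorphism $A$ of $(F,\omega)$ we denote by $F_A$ its mapping torus, with angular coordinate $\phi$. The manifold $F_A\times(-\epsilon,\epsilon)$ with the form $\omega+du\wedge d\phi$ is a \emph{flat collar} of $F_A$.

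\begin{definition}
Let $\rho=(r,\theta)$ be a proper map with connected fibers from an open subset of a symplectic manifold onto $(-\epsilon,\epsilon)\times S^1$, such that $\Pi(dr,d\theta)>0$. The hypersurface $N=\{r=0\}$, fibered by $\theta$, is a wall.
\end{definition}

A wall is a symplectic mapping torus, and remains one after a small perturbation of the form. The flow of the symplectic vector field dual to $d\theta$ identifies a neighborhood of $N$ with a flat collar (cf.\ \cite{MT}, section 4). This identification is canonical. Hence a symplectomorphism preserving $\rho$ acts on the collar through a symplectomorphism of the fiber which commutes with the return map.

\subsection{Kernels}
Fix a connected manifold $M$ and put $R=\Z[\pi_1M]$. For a map $f\colon X\rightarrow Y$ of spaces over $M$ we write $K_j(f)=H_{j+1}(Y,X;R)$. We say that $f$ is an \emph{$R$-equivalence} if all these groups vanish.

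Suppose that $f$ is a $d$-connected degree one map of compact $2d$-manifolds, that $\pi_1Y=\pi_1M$, and that $f$ is an $R$-equivalence on the boundary. Then $K_j(f)=0$ for $j\neq d$. The module $K_d(f)$ is finitely generated and stably free, it is generated by spheres which are nullhomotopic in $Y$, and its $R$-valued intersection form $\langle\cdot,\cdot\rangle$ is unimodular (\cite{Wa70}, chapters 2 and 5).

An automorphism $A$ of a module is \emph{acyclic} if $A-1$ is invertible. The Wang sequence and the Serre spectral sequence give:

\begin{lemma}\label{lem:wang}
A map over $M$ of fiber bundles with base $S^1\times B'$ is an $R$-equivalence if the monodromy along $S^1$ is acyclic on the kernels of the map of fibers.
\end{lemma}

\subsection{Approximately holomorphic sections}
Let $(P^{2d},\omega)$ be closed and integral, so that there is a Hermitian line bundle $L$ with curvature $-i\omega$. Let $J$ be a compatible almost complex structure. We measure sections of $L^k$ with the metric of $k\omega$. A sequence $s_k\in\Gamma(L^k)$ is \emph{approximately holomorphic} if $s_k$ and its derivatives are $O(1)$, while $\bar\partial s_k$ and its derivatives are $O(k^{-1/2})$. It is \emph{$\eta$-transverse} on a set if there $|\nabla s_k|\geq\eta$ whenever $|s_k|\leq\eta$.

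\begin{theorem}[\cite{Do,Au,Mo}]\label{thm:ah}
Let $\sigma_k$ be approximately holomorphic and let $\epsilon>0$. There are $\eta>0$ and an approximately holomorphic sequence $s_k$ which for $k\gg1$ is $\epsilon$-close to $\sigma_k$ in $C^1$ and $\eta$-transverse on $P$. One can also require the same estimate for the derivative along a given closed $J$-complex submanifold, or along the distribution $TN\cap JTN$ of a given closed real hypersurface $N$. For $k\gg1$ the section $s_k$ is positive, and $P\setminus s_k^{-1}(0)$ has the homotopy type of a complex of dimension at most $d$.
\end{theorem}

When $N$ is a wall we always take $J$ preserving its fibers. Then $s_k$ is positive on each fiber, and $\rho$ restricts to the zero set with positive Poisson bracket near $N$.

\begin{remark}\label{rem:cut}
Suppose that $\sigma_k$ is already $\eta_0$-transverse on the $\delta$-neighborhood of a set. Let $\chi$ be a cut-off function for that neighborhood with $|d\chi|=O(1/\delta)$. If $\epsilon\ll\delta\eta_0$, then the sections $s_k+t\chi(\sigma_k-s_k)$, $t\in[0,1]$, satisfy $|\bar\partial|<|\partial|$ on their zero sets. So we may restore $\sigma_k$ near the given set by an isotopy of divisors. The same holds along the fibers of a wall.
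\end{remark}

\section{Knot Surgery along a Divisor}\label{sec:knot}

\subsection{The smooth construction}
Let $X$ be a compact manifold and let $E$ be the transverse zero set of a section of a complex line bundle $\cN$. Put $\nu=\cN|_E$. Let $p\geq3$ be odd and let $s$ be a section of $\nu^{2p}$ with transverse zero set $\Gamma$. If $X$ has boundary, everything is transverse to it. Consider the smooth manifold
\[C=\{(x,y)\in\nu^p\oplus\nu^2\,|\,x^2-y^p=s\},\qquad \pr\colon C\rightarrow E.\]
Over $E\setminus\Gamma$ its fiber is a surface $\Sigma$ of genus $(p-1)/2$ with one end. The map $w=x/y^{(p-1)/2}$ identifies a neighborhood of infinity in $C$ with one in $\nu$. We remove a tube around $E$ from $X$ and glue in a large compact part of $C$, using $w$ and a radial rescaling. The result $X'=X'(s)$ is the \emph{knot surgery} of $X$ along $(E,s)$.

A unit complex number $\lambda$ acts by $(x,y)\mapsto(\lambda^px,\lambda^2y)$. It multiplies $w$ by $\lambda$ and $s$ by $\lambda^{2p}$. Taking $\lambda=e^{i\phi/2p}$ and damping the angle to zero in a collar we obtain diffeomorphisms
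\[\Phi_\phi\colon X'(s)\rightarrow X'(e^{i\phi}s),\qquad g:=\Phi_{2\pi}\in\mathrm{Diff}(X').\]
Let $c\colon X'\rightarrow X$ be the degree one map which equals $\pr$ on $C$ and on that collar, and stretches a second collar radially. Then $c\circ\Phi_\phi=c$.

The surface $\Sigma$ is the double cover of the $y$-plane branched at the vertices of a regular $p$-gon, and $g(x,y)=(-x,e^{2\pi i/p}y)$. Its characteristic polynomial on $H_1(\Sigma)$ is $(t^p+1)/(t+1)$, so $g$ is acyclic there. The cycle $v_0$ over a side of the polygon satisfies
\begin{equation}\label{eq:v0}
v_0\cdot gv_0=\pm1.
\end{equation}

\begin{lemma}\label{lem:smooth}
\begin{enumerate}
\item $g$ is acyclic on $K_*(c)$.
\item If every component of $E$ meets $\Gamma$, then $c$ is an isomorphism on $\pi_1$.
\item Let $X$ be closed and oriented of dimension $2d\geq4$. If $E\setminus\Gamma$ has the homotopy type of a complex of dimension at most $d-1$, then $c$ is $d$-connected.
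\item A stable complex structure on $X$ induces one on $X'$, and stably
\[TX'\cong c^*(TX+\cN^p+\cN^2-\cN^{2p}-\cN).\]
\end{enumerate}
\end{lemma}
\begin{proof}
Over a tube around $\Gamma$ the manifold $C$ retracts onto $\Gamma$ by weighted scaling. Let $E_0$ be the complement of this tube in $E$. By excision
\[K_j(c)=H_{j+1}(E,C;R)=H_{j-1}(E_0,\partial E_0;R\otimes H_1(\Sigma)),\]
and $g$ acts through the local coefficients. This proves point 1. The kernel of $\pi_1C\rightarrow\pi_1E$ is normally generated by loops in a fiber, which die over $\Gamma$. So point 2 follows from Van Kampen's theorem. Under the hypothesis of point 3 every component of $E$ meets $\Gamma$. By duality the group above is $H^{2d-1-j}(E_0;R\otimes H_1(\Sigma))$, which vanishes for $j<d$.

The isomorphism $TC\oplus\nu^{2p}\cong TE\oplus\nu^p\oplus\nu^2$ defines the stable complex structure on $C$ and proves the formula in point 4 there. Outside the tube the formula holds because $\cN$ is trivialized by its section. On the overlap we may deform $s$ to zero. Then the two identifications differ by a constant complex matrix in the trivialization given by $w$, so they are homotopic.
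\end{proof}

\subsection{The symplectic construction}
Let $(X,\omega)$ be symplectic and let $E$ be a divisor. For any connection form $\alpha$ on $\nu$ there is a tube around $E$ in which
\[\omega=\pr^*\omega_E+d(h\alpha),\qquad h=|w|^2/2.\]

\begin{proposition}\label{pro:sympl}
If $s$ is positive, then $X'$ has a symplectic form $\omega'$, inducing the stable complex structure of lemma \ref{lem:smooth}, with the following properties.
\begin{enumerate}
\item $\omega'-c^*\omega$ has a primitive supported in the tube, which may be arbitrarily thin.
\item The maps $\Phi_\phi$, and in particular $g$, are symplectic.
\item If over $U\subset E$ the connection is trivial and $s$ is a non-zero constant, then the new tube over $U$ is a symplectic product $U\times\Sigma$.
\item Consider a compact family of symplectic submanifolds which meet the tube in unions of fibers of $\pr$, and on which $E$ and $s$ restrict to a divisor and a positive section. Then their preimages by $c$ are symplectic.
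\end{enumerate}
\end{proposition}
\begin{proof}
Let $\beta_0$ be the 1-form on $\nu^p\oplus\nu^2$ which is the standard Liouville form on the fibers and vanishes on horizontal vectors. For small $\delta>0$ the form $\pr^*\omega_E+\delta\,d\beta_0$ is symplectic on any given compact set, and the horizontal and vertical spaces are orthogonal. For $G=x^2-y^p-s$ we have along $C$
\[\Pi(\mathrm{Re}\nabla G,\mathrm{Im}\nabla G)=\delta^{-1}\big(|2x|^2+|py^{p-1}|^2\big)+\Pi_E(\mathrm{Re}\nabla s,\mathrm{Im}\nabla s)+O(\delta).\]
The second term is positive over a neighborhood of $\Gamma$, and the first is large over the rest of $E$. So any given compact part of $C$ is symplectic for small $\delta$.

On the end of $C$ replace $\beta_0$ by $\beta=\chi(|w|)\beta_0+\kappa(|w|)\alpha$. Here $\chi$ falls from one to zero. The function $\kappa$ increases from zero, steeply where $\chi$ falls and with positive derivative afterwards. Then $d\beta$ is positive on the fibers of $\pr$, which is a submersion on the end. As in \cite{Th}, the form $\omega'=\pr^*\omega_E+\delta\,d\beta$ is symplectic for small $\delta$. Where $\chi=0$ it equals $\omega$ if we glue by $h=\delta\kappa(|w|)$.

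Points 1 and 3 are clear. The circle action preserves $\beta$, and the damped rotation is the Hamiltonian flow of a function of $h$; this gives point 2. For point 4 apply the same computation to the submanifolds and decrease $\delta$.
\end{proof}

\section{Removal of Lagrangian Double Points}\label{sec:whitney}

\subsection{Adapted divisors}
Let $(P^{2d},\omega)$ be closed and integral. Let $\iota\colon\cL\rightarrow P$ be a Lagrangian immersion of a compact manifold whose only multiple points are transverse double points, none on $\partial\cL$. Assume that $\iota^*L$ has a parallel unit section $e$. This is automatic if the components of $\cL$ are simply connected.

Suppose that some double points are \emph{marked}; there are none if $d=1$. Near a marked point take Darboux coordinates $z\in\C^d$ in which the sheets are $\R^d$ and $i\R^d$. In a small ball of each sheet choose a closed hypersurface which bounds a tubular neighborhood of a circle and equals $\{z_d=0\}$ near the origin. We call these hypersurfaces $H$ and $H'$. They have Euler characteristic zero.

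\begin{definition}\label{def:adapted}
Let $E$ be a divisor cut out by a positive section of $L^k$. It is adapted to $\iota$ if it meets $\iota(\cL)$ exactly in the hypersurfaces $H,H'$, and for each marked point:
\begin{itemize}
\item A neighborhood of $H\cup H'$ is a symplectic product $U\times D^2$, in which $E=U\times0$ and the sheets are $H\times\R$ and $H'\times i\R$.
\item Along $H$ and $H'$, the resulting trivialization of the normal bundle $\nu=L^k|_E$ is homotopic to $e^k$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:adapted}
Let $J$ be prescribed away from the small balls. There is a sequence $s_k$ as in theorem \ref{thm:ah} whose zero set is adapted to $\iota$ for $k\gg1$, after moving $\iota$ by an ambient Hamiltonian isotopy supported near the hypersurfaces $H,H'$. Outside the small balls $\iota^*s_k/e^k$ takes no value in $(-\infty,0]$.
\end{lemma}
\begin{proof}
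Enlarge $\cL$ slightly if it has boundary. Extend $\iota$ to a symplectic immersion of a neighborhood of the zero section of $T^*\cL$, with fibers tangent to $JT\cL$. Near a marked point we take it to be $z=q+i\xi$ on the first sheet and $z=i(q'+i\xi')$ on the second, with $J$ standard. Choose a collar $H\times(-\epsilon,\epsilon)$ whose coordinate extends $q_d$ and is negative inside $H$. It splits the cotangent bundle as $T^*H\times\C$. Let $w$ be the second coordinate and take $J$ to be a product there. Define $w'$ in the same way for $H'$. Near the marked point $w=z_d=iw'$. This gives the product $U\times D^2$, where $U$ is the plumbing of $T^*H$ and $T^*H'$.

Extend $e$ by parallel transport along the cotangent fibers, so that $\nabla=d+i\xi\cdot dq$. The Gaussian $\exp(-k|\xi|^2/2)\,e^k$ is approximately holomorphic \cite{AGM}. Multiply it by a function equal to $\mathrm{erf}(\sqrt k\,w/2)$ near $H$, to $-1$ further inside $H$ and to $1$ further outside, and likewise for $H'$. We have $|\mathrm{erf}(\zeta)\mp1|\leq|e^{-\zeta^2}|$ for $\pm\mathrm{Re}\,\zeta\geq0$. Hence the product is still approximately holomorphic, and the cut-offs cause exponentially small errors.

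Finally multiply by $e^{i\vartheta_k}$, where $\vartheta_k\colon\cL\rightarrow[-\pi/2,\pi/2]$ is bounded in $C^\infty$ and locally constant near the double points. We choose it so that the two values of $e^{i\vartheta_k}e^k$ agree at each unmarked point, and so that the second is $i$ times the first at each marked point. Cut off and add the contributions of the sheets. This defines an approximately holomorphic sequence $\sigma_k$ on $P$.

Near an unmarked point $\iota^*\sigma_k=e^{i\vartheta_k}e^k(1+\zeta)$. The function $\zeta$ has bounded derivative, equals one at the point and satisfies $|\zeta|\leq\exp(-\mathrm{const}\cdot\mathrm{dist}^2)$. So $\mathrm{Re}(1+\zeta)$ has a uniform positive lower bound. Near a marked point, on the first sheet and with $t=\sqrt k\,q_d/2$,
\[\iota^*\sigma_k=e^{i\vartheta_k}e^k\big(\mathrm{erf}(t)+i\,\mathrm{erf}(-it)\,e^{-k|q|^2/2}\big).\]
Both summands are real and have the sign of $t$. The second sheet is symmetric. Thus $\sigma_k$ is uniformly transverse on a neighborhood of $\iota(\cL)$ of fixed small radius. Near $\iota(\cL)$ its zero set is $\{w=0\}$, and along $H$ and $H'$ its normal derivative is homotopic to $e^k$.

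Apply theorem \ref{thm:ah} with small $\epsilon$. By remark \ref{rem:cut}, the zero set of $s_k$ becomes adapted after an isotopy of divisors supported near the hypersurfaces. Such an isotopy is induced by an ambient Hamiltonian one, and we apply its inverse to $\iota$.
\end{proof}

\subsection{Lifting the immersion}\label{ssec:lift}
Let $E$ be any adapted divisor, $d\geq2$. The hypersurfaces $H,H'$ form a Lagrangian immersion in $E$. Apply lemma \ref{lem:adapted} to it, with no marked points and with the line bundle $\nu$. For large odd $p$ we get a positive section $s$ of $\nu^{2p}$ which satisfies the hypothesis of lemma \ref{lem:smooth}(3) and does not vanish on $H\cup H'$. By the second condition in definition \ref{def:adapted} we can shrink $U$ and multiply $s$ by the exponential of a function, so that $s$ is constant on $U$.

Knot surgery replaces $U\times D^2$ by $U\times\Sigma$. We lift $\iota$ to a Lagrangian immersion in $P'$ by replacing the two diameters by embedded arcs $\gamma,\gamma'\subset\Sigma$ with the same ends. Composing the lift with $c$ gives back $\iota$ up to homotopy. The marked point is replaced by one double point for each point of $\gamma\cap\gamma'$. As $\Sigma$ has positive genus, \emph{the arcs can be chosen disjoint, and the double point disappears.}

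The \emph{class} $v\in H_1(\Sigma)$ of an arc is its difference with an arc running near the boundary. Every primitive class occurs. Since the mapping class group is transitive on symplectic pairs, for a suitable sign every pair with $v\cdot v'=\pm1$ is realized by disjoint arcs.

\subsection{A family over the sphere}
We shall need to fill the mapping torus of $g$ from both sides. Give $S^2$ area $4\pi$, with coordinates $(u,\phi)$ near the equator.

\begin{proposition}\label{pro:family}
Let $N\subset P$ be a wall disjoint from $\iota(\cL)$, or the empty set. The knot surgery $c\colon P'\rightarrow P$ of subsection \ref{ssec:lift} can be chosen together with a $(d+1)$-connected knot surgery $\hat c\colon\hat P\rightarrow P\times S^2$, with automorphism $\hat g$, such that:
\begin{enumerate}
\item $\hat P$ has a $\hat g$-invariant symplectic form for which the part over a neighborhood of the equator is a flat collar of $P'_g$. There $\hat g$ and $\hat c$ are induced by $g$ and $c$.
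\item After small isotopies of the walls $N$ and $N\times S^2$, which agree near the equator, their preimages $N'$ and $\hat N$ are walls. Their fibers are knot surgeries of the original fibers and are preserved by $g$ and $\hat g$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\kappa_k$ be the Gaussian section along the equator. The sequence $s_k\otimes\kappa_k$ is uniformly transverse near $P\times\{u=0\}$, also along the fibers of the wall. By theorem \ref{thm:ah} and remark \ref{rem:cut} we get a divisor $\hat E\subset P\times S^2$, equal to $E\times S^2$ near the equator, which meets the fibers of the wall in divisors.

Fix $k$ and repeat the argument on $\hat E$ with the sequence $s\otimes e^{i\phi}\kappa_{2pk}$, which depends on $p$. For large $p$ we get a section $\hat s$, positive on $\hat E$ and on its intersections with the fibers of the wall, to which lemma \ref{lem:smooth}(3) applies. We normalize $s$ as in subsection \ref{ssec:lift}, and rescale $\hat s$ so that $\hat s=e^{i\phi}s$ near the equator. There we also take the tube and the connection to be products.

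To apply proposition \ref{pro:sympl}(4), the map $\rho$ defining a wall must factor through $\pr$ near the divisor. Replace $\rho(z,w)$ by $\rho(z,\chi(|w|)w)$, where $\chi$ rises from zero to one in a thin tube and $|w|\chi'$ is small. Along the divisor write $\Pi(dr,d\theta)=b_1+b_2$, the tangential and the normal part. Both $b_1$ and $b_1+b_2$ are positive. The new bracket is close to $b_1+\chi^2b_2$, so it is positive too. Performing the surgeries in a thinner tube we obtain point 2.

Near the equator the maps $\Phi_\phi$ identify $\hat P$ with $P'_g\times(-\epsilon,\epsilon)$, with the form
\[\omega'+du\wedge d\phi+d(m\,d\phi).\]
Here $m$ is a $g$-invariant function on $P'$. On $C$ it is the contraction of $\delta\beta$ with the generator of $\Phi_\phi$, on the collar it is a function of $h$, and outside it is constant. Replace the last term by $d(\chi(u)m\,d\phi)+b(u)\,du\wedge d\phi$, where $\chi$ vanishes near $u=0$, and $1-\chi$ and $b\geq0$ have compact support. The new form is symplectic, also on the fibers of $\hat N$, as soon as $1+\chi'm+b>0$. This holds for suitable $b$ vanishing near $u=0$, and gives point 1.
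\end{proof}

\section{Symplectic Models of Degree One}\label{sec:models}

The goal of this section is the following.

\begin{proposition}\label{pro:model}
Let $M^{2n}$ be admissible, $n\geq2$. There are a closed integral symplectic manifold $X^{2n}$ and an $n$-connected degree one map $f\colon X\rightarrow M$, such that $TX$ is stably the pullback of a complex bundle on $M$.
\end{proposition}

\subsection{Lagrangian disks in caps}
Let $D^{2d-2}$, $d\geq2$, be closed, connected and integral. Let $(Y,\alpha)$ be its prequantization circle bundle, so $d\alpha=\omega_D$. For an integer $T>1$ collapse the circles at both ends of $(Y\times[1,T],d(t\alpha))$. We get a closed integral manifold $P$, with divisors $D_-$ at $t=1$ and $D_+$ at $t=T$. For $t_0>1$ the set $\Omega=\{t\geq t_0\}$ is a disk bundle over $D_+$ with concave boundary $Y$.

\begin{lemma}\label{lem:cap}
Let $\Lambda\subset Y$ be a generic link of Legendrian spheres, which is the negative end of a union of immersed Lagrangian disks in the symplectization. Then for suitable $T$ and $t_0$ there is a symplectic knot surgery $\Omega'$ of $\Omega$ in which $\Lambda$ bounds disjoint embedded Lagrangian disks lifting the given ones. The divisor is homologous to a multiple of $D_+$, and the hypothesis of lemma \ref{lem:smooth}(3) holds.
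\end{lemma}
\begin{proof}
Place the disks in $P$, equal to $\Lambda\times[1,t_1]$ near $D_-$, and prolong these rays slightly across $D_-$. By genericity we get an immersion with transverse double points. We mark those which are not on $D_-$.

Over $Y\times(1,T)$ the bundle $L$ has a unit section $\mathbf 1$ in which $\nabla=d-it\alpha$. It is parallel along the cylinder over $\Lambda$, and we take $e$ to extend it. Near $D_-$ let $J$ be standard on the normal disks and lifted from $D$ on $\ker\alpha$. Let $s_k$ be given by lemma \ref{lem:adapted}, $\eta$-transverse also along $D_-$, and fix a large $k$. Its zero set meets $D_-$, and we have to move it off.

Near $D_-$ consider $\sigma=\varrho(t)\mathbf 1^k$, where $\varrho>0$ and $\varrho'/\varrho=-kt/(2t-2)$. This section is holomorphic and has a pole along $D_-$. The form $\nabla\sigma/\sigma$ vanishes on $\ker\alpha$ and its norm tends to infinity at $D_-$. Let $\chi$ be a cut-off function equal to one near $D_-$, with small support, and put
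\[E=\{s_k+\epsilon\chi\sigma=0\},\qquad 0<\epsilon\ll1.\]
This set is compact and misses $D_-$. Where $\chi=1$ the derivative of the section along $E$ is $\nabla s_k-s_k\nabla\sigma/\sigma$, whose antilinear part is the small quantity $\bar\partial s_k$. If $|s_k|\leq\eta/2$ its restriction to $\ker\alpha$ has norm at least $\eta/2$. Otherwise its normal component is large. Where $\chi\neq1$ the section is a small perturbation of $s_k$. So $E$ is a divisor.

On the cylinder over $\Lambda$ the quotient $s_k/\sigma$ avoids $(-\infty,0]$. Hence $E$ is still adapted to the original disks. Choose $t_0$ so close to $1$ that $E$ lies in the interior of $\Omega$, and apply subsection \ref{ssec:lift} with disjoint arcs.
\end{proof}

\subsection{Fillings}
Let $S_{\mathrm{ot}}$ be the contact $(2d-1)$-sphere given by the open book with page $T^*S^{d-1}$ and monodromy a negative generalized Dehn twist. It is overtwisted \cite{CMP}. Legendrian surgery along the zero section of a page composes the monodromy with a positive twist (\cite{MT}, appendix). So two $d$-handles give a Weinstein cobordism $W_0$ from $S_{\mathrm{ot}}$ to the standard sphere.

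The construction is $O(d)$-equivariant, and a reflection acts by $-1$ on $H_d(W_0)=\Z^2$. Thus $c_{d/2}(W_0)=0$ if $d$ is even, and for every $d$ the complex bundle $TW_0$ is stably trivial. Let $S_0$ be the closed manifold obtained by adding two balls to $W_0$. Its signature vanishes, because the level $S^{d-1}\times S^d$ between the handles carries a non-zero class of square zero. Hence the stable framing extends to $S_0$ (\cite{KM}, proof of theorem 3.1). We give $S_0$ this framing, $S^d\times S^d$ the standard bounding one, and both the induced stable complex structures.

\begin{lemma}\label{lem:filling}
Let $W^{2d}$, $d\geq2$, be a compact connected stably complex manifold with handles of index at most $d$. Let $Y=\partial W$ carry a contact structure inducing the given stable complex structure. Then there are a link $\Lambda\subset Y$ as in lemma \ref{lem:cap}, with Weinstein handles $h_\Lambda$, a Weinstein filling $V$ of the Legendrian surgery along $\Lambda$, and a diffeomorphism of stably complex manifolds relative to the boundary
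\[(W\cup h_\Lambda)\#S_1\cong V\#S_2,\qquad S_i=S_0\#k_i(S^d\times S^d).\]
The map to $W$ which collapses $S_1$ and sends the cores of $h_\Lambda$ to the immersed disks is nullhomotopic on the punctured $S_2$. If $d\geq3$, then $V$ contains a copy of $W$.
\end{lemma}
\begin{proof}
\emph{Stage 1.} We find a Weinstein domain $W^+$ and a stably complex cobordism $T_2$ from $Y$ to $Y^+=\partial W^+$, made of $d$-handles attached along nullhomotopic spheres, with $W\cup T_2\cong W^+\#k_2(S^d\times S^d)$. The cores, closed up by nullhomotopies in $Y$, will represent the spheres of the summands. For $d\geq3$ take $W^+=W$, by Eliashberg's existence theorem (\cite{CE}, chapter 13).

For $d=2$ we need Legendrian attaching circles with prescribed Thurston--Bennequin invariants and rotation numbers, of the correct parity \cite{Go98}. Tying a right-handed trefoil raises the first invariant by two and preserves the second. So after tying enough pairs of trefoils in each circle we reach the required values by stabilizations. This defines $W^+$. The knots we tied have Arf invariant zero, so they arise from the unknot by band-pass moves \cite{Ka}. Each move is effected by attaching two 2-handles along a $0$-framed Hopf link, which adds a summand $S^2\times S^2$. These links lie in the complement of an unknotted arc in a ball and have linking number zero with it. So they are nullhomotopic in $Y$, and they define $T_2$.

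\emph{Stage 2.} Let $T_1=(Y\times[0,1])\#k_1(S^d\times S^d)$. We want to represent the stable structures of $T_1$ and $T_2$ by almost complex structures which agree at the bottom and induce the given contact structures at the tops $Y$ and $Y^+$. The only obstruction is an integer, one half of the difference between an Euler number and a top Chern number \cite{Su}. It changes by one, in opposite directions, when a trivial summand $S^d\times S^d$ is added to $T_1$ or to $T_2$. So we can make it vanish.

Realize the structure at the bottom by an overtwisted contact structure \cite{El89,BEM}. Then $T_1$ and $T_2$ are Weinstein cobordisms with only $d$-handles (\cite{CE}, chapter 13; overtwistedness covers the case $d=2$). Take the connected sum of all levels with $S_{\mathrm{ot}}$, and call the common bottom $Y_0$. Contact structures with a fixed overtwisted disk satisfy the parametric h-principle \cite{El89,BEM}. Hence the tops are isotopic to $Y\#S_{\mathrm{ot}}$ and $Y^+\#S_{\mathrm{ot}}$, by isotopies which realize the given homotopies of almost contact structures. Attach $W_0$ to both. We obtain two families of Weinstein $d$-handles $h_1,h_2$ on $Y_0$, leading to $Y$ and to $Y^+$, with
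\[W\cup h_1\cong W\#S_1,\qquad W\cup h_2\cong W^+\#S_2.\]

\emph{Stage 3.} Generically the two attaching links are disjoint, so the families can be attached in either order. Let $\Lambda\subset Y$ be the attaching link of $h_2$ after $h_1$ has been attached. Put $V=W^+\cup h_1$. The two descriptions of $W\cup h_1\cup h_2$ give the diffeomorphism.

The cobordism $(Y_0\times[0,1])\cup h_1\cup h_2$ is homotopy equivalent to the wedge of $Y$ with the $d$-spheres of $S_1$ and $S_2$. On these its complex tangent bundle is stably trivial. Collapsing them gives a retraction onto the level $Y$, covered by a map of stable complex tangent bundles. It sends the Lagrangian cores of $h_2$ to formal Lagrangian disks bounded by $\Lambda$. The area condition holds because $\Lambda$ is Legendrian. The Gromov--Lees theorem \cite{EMi} deforms them to immersed Lagrangian disks.
\end{proof}

\subsection{The induction}
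Let $\cA\rightarrow M$ be the line bundle with $c_1(\cA)=a$, and let $\xi$ be a stable complex bundle on $M$. A \emph{$\xi$-manifold} is a manifold with a map $f$ to $M$ and a stable isomorphism of its tangent bundle with $f^*\xi$. A \emph{flag} is a closed $\xi$-manifold $M_n$ of degree one over $M$, together with submanifolds $M_n\supset M_{n-1}\supset\cdots$, each the transverse zero set of a section of $f^*\cA$ on the previous one. Then $M_d$ is a $\xi_d$-manifold of dimension $2d$, where $\xi_d=\xi-(n-d)\cA$.

We can replace $M_d$ by any $\xi_d$-bordant manifold. Indeed, attaching the disk bundle of $\cA$ over the bordism to $M_{d+1}\times[0,1]$ gives a bordism of $M_{d+1}$, and we continue upwards.

\begin{proof}[Proof of proposition \ref{pro:model}]
We show by induction on $d$ that for some $\xi$ there is a flag such that $M_d\rightarrow M$ is $d$-connected, and $M_d$ has a symplectic form in the class $2\pi f^*a$ which induces its stable complex structure.

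\emph{The case $d=1$.} Start with $M_n=M$ and replace $a$ by $\ell a$, $\ell\gg1$. The homology class of $M_1$ is $\ell^{n-1}$ times a fixed one. By the Atiyah--Hirzebruch spectral sequence, homologous $\xi_1$-surfaces differ in bordism by a bounded number of tori. So $M_1$ is bordant to a connected surface of genus $O(\ell^{n-1})$ which is surjective on $\pi_1$. The degree of $\xi_1$ on it is even, and equals $-(n-1)\ell^na^n+O(\ell^{n-1})$. Add trivial handles until this is the Euler characteristic, and take an area form.

\emph{Preparation of the step.} Let $d\geq2$ and assume the claim for $D=M_{d-1}$. Write $M_d=W\cup_Y\Omega$, with $\Omega$ a tube around $D$. The section lifts $W\rightarrow M$ to the circle bundle $Y_M$ of $\cA$. By surgery in the interior of $W$ we make $W\rightarrow Y_M$ a $d$-connected map. Since $Y\rightarrow Y_M$ is $(d-1)$-connected, so is the pair $(W,Y)$.

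For $d\geq3$ it follows that $W$ has a decomposition with handles of index at most $d$ \cite{Wa71}. For $d=2$, close up the core of each 1-handle relative to $Y$ to a nullhomotopic loop, using an arc in $Y$. Surgery on these loops trades the 1-handles for 2-handles, with the same conclusion.

The map $\pi_d(Y_M,Y)=\pi_d(M,D)\rightarrow\pi_d(M,M_d)$ is onto and factors through $\pi_d(Y_M,W)=0$. So $M_d\rightarrow M$ is $d$-connected. Let $o$ be the order of the framed bordism group in dimension $2d$. If $d$ is odd, we add to $W$ as connected summands $o$ copies of $S_0$ and $o$ copies of $S^d\times S^d$. This does not change the bordism class.

\emph{The symplectic manifold.} Apply lemmas \ref{lem:filling} and \ref{lem:cap}. A neighborhood of $Y$ and the embedded disks in $\Omega'$ is the Weinstein cobordism $h_\Lambda$. After rescaling $V$ and adding a collar we obtain the closed symplectic manifold
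\[X=V\cup(\Omega'\setminus h_\Lambda).\]
The divisor $E$ and the section $s$ are defined by sections of powers of $f^*\cA$. Extend these smoothly to $M_n$, transversely on each of $M_d,\dots,M_n$, and perform the smooth knot surgery. By lemma \ref{lem:smooth} we get a flag $M_n'\supset\dots\supset M_d'=W\cup\Omega'$ for a new bundle $\xi'$, and $M_d'\rightarrow M$ is $d$-connected. As stably complex manifolds
\[M_d'\#S_1\cong X\#S_2.\]
The map to $M$ is nullhomotopic on the punctured $S_2$, which thereby receives a complex framing. This framing extends to $S_2$, because the top cell of a framed manifold splits off stably. Therefore $X$ inherits a $\xi'_d$-structure inducing its stable complex structure, and $X\rightarrow M$ is $d$-connected.

Together with the Liouville form of $V$, the symplectic form defines a class in $H^2(\Omega',Y\cup h_\Lambda;\R)$. By proposition \ref{pro:sympl}(1), its image in $H^2(\Omega',Y;\R)$ is a positive multiple of the pullback of the Thom class of $\Omega$. So after rescaling the symplectic class of $X$ is $2\pi f^*a$.

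\emph{The bordism class.} We have $[X]-[M_d']=[S_1]-[S_2]$. The framing of $S_2$ differs from the given one by a map to the unitary group $U$. With the given framings the right hand side vanishes. If $d$ is even then $[S_2,U]=0$, so $[X]=[M_d']$.

If $d$ is odd, the difference lies in the finite group generated by the changes of class caused by complex reframings of $S_0$ and of $S^d\times S^d$. Every element of that group is a sum of at most $o$ such changes. Since $X$ contains $o$ summands of each kind, we can cancel the difference by reframing them. This does not alter the stable complex structure of $X$. Thus $X$ can replace $M_d'$ in the flag, which completes the induction.
\end{proof}

\section{Acyclic Monodromy}\label{sec:acyclic}

\begin{proposition}\label{pro:acyclic}
Let $P^{2d}$, $d\geq3$, be closed and integral, and let $N\subset P$ be a wall or the empty set. Let $f$ be a $d$-connected degree one map from $P$ to a closed manifold with fundamental group $\pi_1M$. Assume that $K=K_d(f)$ is a direct sum of stably free modules, one for each component of $P\setminus N$. Assume that each component is surjective on $\pi_1$, and that its module is generated by spheres in it on which $f$ is nullhomotopic and $TP$ is trivial.

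Then there are a knot surgery $c\colon P'\rightarrow P$ as in proposition \ref{pro:family} and a product $\psi$ of generalized Dehn twists and their inverses, such that $g\psi$ is acyclic on $K_d(fc)$. The twists are along spheres disjoint from $N'$ on which $fc$ is nullhomotopic.

If $d$ is even and $N$ is empty, some product of conjugates of $g^{\pm1}$, in the group generated by $g$ and such twists, is acyclic on $K_d(fc)$.
\end{proposition}
\begin{proof}
\emph{Stage 1. The spheres.} We make the following choices in each component of $P\setminus N$. Take generators $s_1,\dots,s_l$ of its module whose module of relations $\mathcal R_0\subset R^l$ is free, of rank $r$. Let $(p_{ij})$ be the $l\times r$ matrix of a retraction $R^l\rightarrow\mathcal R_0\cong R^r$. Represent the generators by immersed Lagrangian spheres \cite{EMi}. Add $r$ Whitney spheres, each with one double point, in disjoint Darboux balls. They represent $s_{l+1}=\dots=s_{l+r}=0$.

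Write $p_{ij}$ as a sum of group elements with signs. For each term, drag a point of the $i$-th sphere by a Hamiltonian isotopy to create an intersection with the $j$-th Whitney sphere, labeled by that group element. Mark this point. Also mark the self-intersections of all the spheres.

Apply proposition \ref{pro:family} and lift the spheres, with disjoint arcs at the self-intersections. We obtain embedded Lagrangian spheres $L_i\subset P'$. There is an orthogonal splitting $K_d(fc)=K\oplus K_d(c)$, and $g$ is the identity on $K$ and acyclic on $K_d(c)$. A lift with all arcs near the boundary of the tube is $g$-invariant, so its class is in $K$. Hence
\[[L_i]=s_i+k_i,\qquad k_i=\sum[H\times v]\in K_d(c),\]
where the sum runs over the hypersurfaces $H$ on the $i$-th sphere and $v$ is the class of the corresponding arc. We have $g[H\times v]=[H\times gv]$. At a marked point with label $\mu\in\pi_1M$,
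\[\langle H\times v,H'\times v'\rangle=\pm\mu\,(v\cdot v').\]
All other products of such classes vanish, since $\chi(H)=0$.

Put $\lk(k,k')=\langle(1-g^{-1})^{-1}k,k'\rangle$, and define $\lk$ on $H_1(\Sigma)$ by the same formula. There $\lk(v,v')-\lk(v',v)=v\cdot v'$. At every marked point we take $v=v_0$ and $v'=\pm(1-g^{-1})v_0$. By (\ref{eq:v0})
\[\lk(v',v)=0,\qquad\lk(v,v')=v\cdot v'=\pm1.\]
At a self-intersection we choose the sign which allows disjoint arcs. At the other marked points we choose it so that $\lk(k_i,k_{l+j})=p_{ij}$.

\emph{Stage 2. Acyclicity.} By the Picard--Lefschetz formula, a twist along $L_j$ or its inverse acts by $\tau_j(y)=y+\epsilon_j\langle y,L_j\rangle L_j$. If $d$ is odd both signs $\epsilon_j$ are available. If $d$ is even then $\epsilon_j=-\langle L_j,L_j\rangle/2$. Let $\psi=\tau_1\tau_2\cdots$, listing one component after another. Then
\[\psi y=y+\sum_jx_jL_j,\qquad\epsilon_jx_j=\Big\langle y+\sum_{i>j}x_iL_i,L_j\Big\rangle.\]
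Split $y=y_0+y_1$ and $z=z_0+z_1$ in $K\oplus K_d(c)$. The equation $(g\psi-1)y=z$ reads
\[\sum_jx_js_j=z_0,\qquad(g-1)y_1+g\sum_jx_jk_j=z_1.\]
The second equation determines $y_1$. Eliminating it, we are left with
\[\sum_jx_js_j=z_0,\qquad\sum_ix_ib_{ij}-\langle y_0,s_j\rangle=\langle(g-1)^{-1}z_1,k_j\rangle,\]
where
\[b_{ij}=\lk(k_i,k_j)+\begin{cases}0&i<j,\\ \epsilon_j&i=j,\\-\langle L_i,L_j\rangle&i>j.\end{cases}\]
Since $K$ is unimodular, $\langle y_0,\cdot\rangle$ runs exactly once through the functionals which vanish on the relations among the $s_j$. So $g\psi$ is acyclic if the form $b$ is unimodular on the module of relations. Different components are orthogonal for $b$, and for one component this module is $\mathcal R_0\oplus R^r$.

On $R^r$ the form $b$ is diagonal, because the Whitney spheres are disjoint. For $j>l$ only the double point of the Whitney sphere contributes to $\lk(k_j,k_j)$, which is therefore $\pm1$. For odd $d$ we choose $\epsilon_j$ to cancel it. For even $d$ we have $2\lk(k_j,k_j)=\langle L_j,L_j\rangle=-2\epsilon_j$. So $b$ vanishes on $R^r$.

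For $i\leq l$ we have $b_{i,l+j}=p_{ij}$. Since $s_{l+j}=0$ and $g$ is an isometry,
\[b_{l+j,i}=\langle(g-1)^{-1}k_{l+j},k_i\rangle=-(-1)^d\,\overline{p_{ij}}.\]
Hence on $\mathcal R_0\oplus R^r$ the matrix of $b$ is $\left(\begin{smallmatrix}*&1\\ \pm1&0\end{smallmatrix}\right)$, which is invertible.

\emph{Stage 3. Conjugates of $g$.} Let $d$ be even and $N$ empty. In stage 1 add one more nullhomotopic immersed sphere, meeting all the others. Mark its self-intersections and one intersection with each of the other spheres. At the latter points use $v=v'=v_0$. This does not change $b$. The new sphere lifts to an embedded one $O$, and
\[\langle L_i,O\rangle=0,\qquad\langle L_i,gO\rangle\in\pm\pi_1M.\]
So the reflection $\tau_i$ of $K_d(fc)$ commutes with $\tau_O$ and satisfies the braid relation with $g\tau_Og^{-1}$. Modulo the normal closure of $g$ this forces $\tau_i=\tau_O$.

A unimodular symmetric form over $\Z$ with an acyclic isometry is even, so it has even rank. This applies to $K_d(fc)\otimes_R\Z$ and to $K_d(c)\otimes_R\Z$. Thus the rank $l-r$ of $K\otimes_R\Z$ is even, and so is $l+r$. It follows that the action of $g\psi$ belongs to the normal closure of $g$.
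\end{proof}

\section{Proofs of the Main Theorems}\label{sec:proofs}

\subsection{A wall with the homology of $M\times S^1$}
Let $M^{2n}$ be admissible, with $n\geq4$ even. Denote the hemispheres of $S^2$ by $D_\pm$.

\begin{lemma}\label{lem:Q}
There is a closed symplectic manifold $Q=Q_+\cup_NQ_-$, split by a wall $N$, with a degree one map to $M\times S^2$. It restricts to an $R$-equivalence $N\rightarrow M\times S^1$ and to $(n+1)$-connected maps $Q_\pm\rightarrow M\times D_\pm$. The fiber $X'$ of $N$ is $n$-connected over $M$, and the return map is acyclic on its kernel.
\end{lemma}
\begin{proof}
Apply proposition \ref{pro:acyclic} to the model $X\rightarrow M$ of proposition \ref{pro:model}. We get $X'\rightarrow M$, with kernel $K'$ in degree $n$, and an acyclic product $A=\prod_ih_ig^{\pm1}h_i^{-1}$. Proposition \ref{pro:family} gives $\hat X=\hat X_+\cup\hat X_-$, split along a flat collar of $X'_g$. By lemma \ref{lem:wang} the map $\hat c$ is an $R$-equivalence over the equator. So by Mayer--Vietoris and lemma \ref{lem:smooth}(2) both maps $\hat X_\pm\rightarrow X\times D_\pm$ are $(n+1)$-connected.

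Remove from $D_+$ one disk for each factor of $A$. Over the remainder take the flat $X'$-bundle whose monodromies are these factors. Double it across the equator and add an area form of the base. Each boundary component has a flat collar of $X'_g$, and we fill it with $\hat X_+$ or $\hat X_-$ according to its orientation. This defines $Q$, with $N=X'_A$.

The fillings map to $M$. The $h_i$ preserve the map $X'\rightarrow M$ up to homotopy, and the holed disk retracts onto its inner boundary circles joined by a tree. So the maps extend over $Q_+$, and by symmetry over $Q_-$. The map to $S^2$ is the evident one.

By Van Kampen $\pi_1Q_\pm=\pi_1M$. None of the pieces or interfaces has kernel in degrees below $n$. In degree $n$ the kernel of the flat bundle is the module of coinvariants of $K'$, which is zero because $A$ is acyclic. The kernel of $\hat X_\pm$ in degree $n$ is that of $X$, and it comes from the boundary. So $K_j(Q_\pm\rightarrow M\times D_\pm)=0$ for $j\leq n$.
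\end{proof}

Perturb and rescale the form so that $Q$ is integral. The kernel of $Q\rightarrow M\times S^2$ is the sum of the kernels of $Q_+$ and $Q_-$. As $n+1$ is odd, every complex bundle of rank $n+1$ over $S^{n+1}$ is trivial. So proposition \ref{pro:acyclic} applies to $(Q,N)$. From now on $g$ denotes the automorphism of this second knot surgery. Let $F$ be the fiber of $N'$ and let $A'$ be its return map. Then $A'$ and $g$ are commuting symplectomorphisms of $F$. Both mapping tori can be filled from either side:

\begin{itemize}
\item[(a)] The halves $Q'_\pm$ of $Q'$ meet along a flat collar of $F_{A'}$. They carry the symplectomorphism $\Theta=g\psi$, which acts as $g$ on the collar. It is acyclic on the kernels of $Q'\rightarrow M\times S^2$ and of $N'\rightarrow M\times S^1$. By Mayer--Vietoris it is acyclic on those of $Q'_\pm\rightarrow M\times D_\pm$.
\item[(b)] The equator splits the fiber of $\hat N$ into halves $F_\pm$, which meet along a flat collar of $F_g$. They carry two commuting symplectomorphisms, the return map $\hat A$ and $\hat g$, which act as $A'$ and $g$ on the collar. They are knot surgeries of $X'\times D_\pm$.
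\end{itemize}
The manifolds $F$, $Q'_\pm$ and $F_\pm$ have fundamental group $\pi_1M$ by lemma \ref{lem:smooth}(2). Indeed, each component of the relevant divisor contains a closed symplectic manifold of positive dimension, on which $\nu^{2p}$ is non-trivial.

\subsection{The manifold $Z$}
Let $S\rightarrow S^2$ be the symplectic fiber sum of two rational elliptic surfaces, with a product structure near the equator. Let $\Delta_\pm$ be regular fibers over the poles, and let $\lambda\colon S\setminus(\Delta_+\cup\Delta_-)\rightarrow S^1$ be the longitude. Let $T$ be the Lagrangian torus which is the product of the equator and an essential simple curve in the fiber. Both halves of $S$ are simply connected, so there is an immersed sphere meeting $T$ once. Therefore $S\setminus T$ is simply connected, and a small perturbation of the form makes $T$ symplectic \cite{Go95}.

Let $T^8=T_1\times\dots\times T_4$ be a product of four copies of $T$. Let $Z_i$ be the product in which $T_i$ is replaced by $S$. We define $Z$ as the symplectic sum \cite{Go95} of $T^8\times S^2$ with $Z_1,\dots,Z_4$ along four copies of $T^8$. The $i$-th summand kills $\pi_1T_i$ and its meridian, so $Z$ is simply connected. Clearly $\chi(Z)=0$.

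Let $B_i^\pm=\Delta_\pm\times T^6\subset Z_i$. These are disjoint divisors of $Z$ with trivial normal bundle. Evaluating $\lambda$ on the $i$-th factor defines, after a homotopy near the gluing regions, maps $\lambda_i\colon Z\setminus(B_i^+\cup B_i^-)\rightarrow S^1$. Let $Z_0$ be the complement of tubes around the eight divisors.

\begin{proof}[Proof of theorem \ref{thm:product}]
The pair $(A',g)$ defines a flat $F$-bundle over $S^1\times S^1$. Pull it back to $Z_0$ by $(\lambda_1+\lambda_2,\lambda_3+\lambda_4)$, and give it the sum of the symplectic forms of fiber and base. We extend it over the tubes.

For $i=1,2$ choose a symplectic product tube $B_i^\pm\times D^2$, framed so that $\lambda_1+\lambda_2$ is homotopic to the angular coordinate up to sign. After a homotopy it equals this coordinate, and $\lambda_3+\lambda_4$ is pulled back from $B_i^\pm$. Near the boundary of the tube our manifold is then a flat bundle over $B_i^\pm$. Its fiber is a flat collar of $F_{A'}$, and its monodromy is $g$ along $\lambda_3+\lambda_4$. By (a) we can glue in the flat bundle with fiber $Q'_+$ or $Q'_-$, according to the sign, and monodromy $\Theta$.

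For $i=3,4$ use the given product tube and let $\{i,j\}=\{3,4\}$. Now the fiber over $B_i^\pm$ is a flat collar of $F_g$, with monodromy $A'$ along $\lambda_1+\lambda_2$ and $g$ along $\lambda_j$. By (b) we can glue in the flat bundle with fiber $F_+$ or $F_-$ and monodromies $\hat A$ and $\hat g$. The result is a closed symplectic manifold $\mathcal X$.

The maps from $N'$, $Q'$ and $\hat N$ to $M$ all factor through $Q$, and they are strictly invariant under $g$ and $\hat g$. The Dehn twists in $\Theta$ preserve the map to $M$ up to a homotopy which is constant near $N'$. So these maps fit together. Extending the projection to $Z_0$ over the tubes, we get $\mathcal X\rightarrow M\times Z$.

Decompose $Z$ into the eight tubes and the five parts of $Z_0$ coming from the summands. Over each piece and each interface our map is an isomorphism on $\pi_1$. We claim that it is also an $R$-equivalence. Each of them has a circle factor on which $(\lambda_1+\lambda_2,\lambda_3+\lambda_4)$ has degree $(1,0)$, and another on which it has degree $(0,1)$.

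Over the tubes with $i=1,2$ the claim follows from (a) and lemma \ref{lem:wang}, applied to the second circle. Everywhere else the map factors, by collapsing the second knot surgery, through a bundle with fiber $X'$ or $X'\times D_\pm$. The first factor is an $R$-equivalence by lemmas \ref{lem:smooth}(1) and \ref{lem:wang}, applied to the second circle. The second factor is an $R$-equivalence by lemmas \ref{lem:Q} and \ref{lem:wang}, applied to the first circle.

By Van Kampen and Mayer--Vietoris, $\mathcal X\rightarrow M\times Z$ is an isomorphism on $\pi_1$ and an $R$-equivalence. Since $Z$ is simply connected, $R$ is the group ring of $\pi_1(M\times Z)$. So the map is a homotopy equivalence.
\end{proof}

\subsection{From homotopy equivalences to fiber bundles}
We use twice the twistor fibration of an even dimensional sphere
\[\mathrm{Tw}_l=SO(2l+1)/U(l)\longrightarrow S^{2l}.\]
Its total space is a projective flag manifold. Its fiber $SO(2l)/U(l)$ is simply connected and has a complex structure invariant under the structure group.

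\begin{proof}[Proof of theorem \ref{thm:main}]
We first find an admissible manifold fibering over $B$. Let $B_1$ be the sphere bundle of $\det TB\oplus\R^j$, where $j\in\{2,3\}$ makes its dimension even. It is orientable. Let $B_2\rightarrow B_1$ be the bundle of positive orthogonal complex structures on $TB_1$. It is almost complex, of dimension $2l$ say. Let $B_3\rightarrow B_2$ be the pullback of $\mathrm{Tw}_l$ by a degree one map $B_2\rightarrow S^{2l}$. Then $B_3$ is almost complex and maps with degree $\pm1$ to $\mathrm{Tw}_l$. So it has a class of degree two with non-zero top power. Stable complex structures exist for both orientations, hence $B_3$ is admissible.

Multiplying by 2-spheres we get an admissible $M$ of dimension $4m\geq8$ which fibers over $B$ with simply connected fiber. Let $\mathcal X\simeq M\times Z$ be given by theorem \ref{thm:product}. Since $\chi(Z)=0$, the induced homotopy equivalence $M\times Z\times Z\rightarrow\mathcal X\times Z$ is simple \cite{KS}.

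We now argue as in \cite{Ma}. For large $l$ this equivalence is homotopic to an embedding of $M\times Z\times Z$ in the interior of $\mathcal X\times Z\times D^{2l+1}$. The complement of a tubular neighborhood is an s-cobordism. So $\mathcal X\times Z\times S^{2l}$ is diffeomorphic to an $S^{2l}$-bundle over $M\times Z\times Z$. Consider
\[X=\mathcal X\times Z\times\mathrm{Tw}_l\longrightarrow\mathcal X\times Z\times S^{2l}\longrightarrow M\times Z\times Z\longrightarrow M\longrightarrow B.\]
The manifold $X$ is a product of closed symplectic manifolds. Each arrow is a submersion of closed manifolds with simply connected fiber. Hence the composition is a smooth fiber bundle with simply connected fiber.
\end{proof}

\subsection{Further directions}\label{ssec:further}

Our methods do not decide whether an admissible almost complex manifold of dimension at least six is itself symplectic. Knot surgery changes the Euler characteristic, and we cancel its effect only in the presence of circle factors. It also changes the Pontryagin classes, which is why theorem \ref{thm:product} controls only the homotopy type.

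It would be interesting to have a foliated version of theorem \ref{thm:main}. Given a foliation of a closed manifold without transverse invariant measure, is there a fiber bundle over it on which the pullback foliation is 2-calibrated? In codimension greater than one a new idea seems necessary, because divisors can no longer be expected to be transverse to all the leaves.

\end{document}
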